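# Optimal unique continuation for almost every metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study unique continuation for the Laplace and Helmholtz equations with smooth variable coefficients in dimension $n\ge3$. The best Hölder exponent of conditional stability, which sets the optimal rate of numerical approximation, is determined for almost every coefficient and arbitrary Lipschitz geometry. It is the minimum over the target set of the $n$-harmonic measure of the data set. The proof shows that, almost surely, a Carleman estimate with subexponential loss holds exactly when its weight is $n$-subharmonic, a weaker condition than pseudoconvexity. Applied at small scales, the same argument gives the upper bound in Yau's nodal set conjecture, up to an arbitrarily small power, for almost every smooth metric.

## 1 Introduction

The model for quantitative continuation is the two-constants theorem of complex analysis. If a holomorphic function is bounded by one in a plane domain and by $\delta$ on a subdomain, then it is bounded by $\delta^{w(x)}$ at $x$, where $w$ is the harmonic measure of the subdomain. Thus the best exponent for an ill-posed problem is found by solving a well-posed one. The underlying reason is that $\log|f|$ is subharmonic.

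For elliptic equations in three or more dimensions this mechanism is missing. Hölder stability still follows from chains of three-ball inequalities or from Carleman estimates [1], [11], [13], but these arguments do not identify the best exponent. For harmonic functions, Zahariuta's theory [23] describes it through an envelope of the solutions themselves. Its value has been computed in symmetric configurations, such as concentric balls [4].

The exponent also governs numerical approximation. It appears in the error bounds for primal-dual finite element methods [3] and least squares methods [6], [17]. For concentric balls, Burman, Nechita and Oksanen [4] proved that it gives the best possible balance between convergence and sensitivity to noise. To know the optimal rate in other geometries one has to find the exponent.

The missing subharmonicity is felt in the study of nodal sets as well. Yau conjectured that the zero set of a Laplace eigenfunction with eigenvalue $\lambda$ has hypersurface measure comparable to $\lambda^{1/2}$. Donnelly and Fefferman [7] proved this for analytic metrics. For smooth metrics, Logunov proved the lower bound [15] and a polynomial upper bound [14]. Recent preprints give smooth counterexamples to the upper bound [18], including one that violates it by a power of $\lambda$ [19].

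We recover subharmonicity by perturbing the coefficients at random. We use regularised determinants, as in the probabilistic Weyl laws of [8], and obtain densities by differentiating a convex functional, as in [2]. The probabilistic step is a quantitative relative of the transversality method of [21]. The closest work on exponentially small singular values is [10], which treats the $\bar\partial$ operator on surfaces.

### 1.1 Unique continuation problem

Let $n\ge3$. For a symmetric positive definite matrix $a$, put $\rho(a):=(\det a)^{1/(n-2)}$ and $\hat a:=(\det a)^{-1/n}a$. Given a smooth field of such matrices and $\lambda\ge0$, let
$$Pu:=-\nabla\cdot(a\nabla u)-\lambda\rho(a)u.\tag{1}$$
Then $P=\rho(a)(-\Delta_g-\lambda)$ for $g=\rho(a)a^{-1}$, and every metric arises in this way. The case $\lambda=0$ is the conductivity equation.

Let $\Omega\subset\mathbb R^n$ be a bounded connected Lipschitz domain, and let $\omega,B\Subset\Omega$ be nonempty open sets, with $\omega$ Lipschitz. The problem is to recover $u|_B$ from $u|_\omega$ when $Pu=0$ in $\Omega$. Writing $\|\cdot\|_D$ for the $L^2(D)$-norm, we ask for which $\theta\in(0,1]$ all solutions satisfy
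$$\|u\|_B\le C\|u\|_\omega^{\theta}\|u\|_\Omega^{1-\theta}.\tag{2}$$

The answer involves the $n$-Laplacian of $g$,
$$L_a\phi:=\nabla\cdot\mathcal A(x,\nabla\phi),\qquad \mathcal A(x,\xi):=(\hat a\xi\cdot\xi)^{(n-2)/2}\hat a\xi.\tag{3}$$
The *$n$-harmonic measure* of $\omega$ is the function $w\in W_0^{1,n}(\Omega)\cap C(\overline\Omega)$ with $w=1$ on $\overline\omega$ and $L_aw=0$ in $\Omega\setminus\overline\omega$.

"Almost every" has the following meaning. Take any uniformly positive definite $a_0$ whose derivatives of all orders are bounded. Let $E_l$ be a basis of the symmetric matrices, let $e_k(x):=\cos k\cdot x+\sin k\cdot x$, and set
$$a=a_0+W,\qquad W=\sum_{k\in\mathbb Z^n}\sum_l t_{k,l}\,e_kE_l.\tag{4}$$
The $t_{k,l}$ are independent and uniformly distributed on $[-\sigma_k,\sigma_k]$, where $\sigma_k=\sigma_0\exp(-\log^2(1+|k|))$. The amplitude $\sigma_0>0$ is any number small enough that $a\ge a_0/2$. All realisations lie in a bounded subset of $C^\infty$, which shrinks to $a_0$ as $\sigma_0\to0$.

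### 1.2 Motivation and outline

We prove that, almost surely and in all geometries at once, the critical exponent in (2) is
$$\alpha=\min_{\overline B}w$$
(Theorem 2). In [4], approximations $u_h$ computed from perturbed data $u|_\omega+\delta q$ are compared through bounds of the form
$$\|u-u_h\|_B\lesssim h^{\alpha_1k}\|u\|_{H^{k+1}(\Omega)}+h^{(\alpha_2-1)k}\|\delta q\|_\omega.\tag{5}$$
It follows that $\alpha$ is the supremum of $\alpha_1/(1+\alpha_1-\alpha_2)$ over all methods (Corollary 1).

The main step is Theorem 1. Almost surely, the Carleman estimate
$$\|e^{\tau\phi}u\|\le e^{\epsilon\tau}\|e^{\tau\phi}Pu\|,\qquad \tau\ge\tau_0(\epsilon),\tag{6}$$
holds for all $\epsilon>0$ precisely when $L_a\phi\ge0$. For comparison, take $a=\mathrm{Id}$ and $\nu=\nabla\phi/|\nabla\phi|$. An estimate with polynomial loss requires Hörmander's condition
$$D^2\phi(\nu,\nu)+D^2\phi(\xi,\xi)\ge0$$
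for *every* unit vector $\xi\perp\nu$, see [11], [24]. The inequality $L_a\phi\ge0$ asks only that this hold *on average* over $\xi$.

Since our argument is uniform across scales, it also shows that for almost every smooth metric on a closed manifold all eigenfunctions satisfy
$$\mathcal H^{n-1}(\{u=0\})\le C_\epsilon\lambda^{1/2+\epsilon}\quad\text{for every }\epsilon>0\tag{7}$$
(Theorem 3).

Section 2 contains a deterministic index formula, and Section 3 combines it with a probabilistic argument to prove (6). Stability and error estimates are treated in Section 4, and nodal sets in Section 5. Solutions are real valued. Function spaces are complexified where spectral theory requires it.

## 2 A local index formula

In this section we count the approximate null functions of a conjugated operator and of its adjoint. The difference of their densities turns out to be the $n$-Laplacian of the weight.

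Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^n$. Consider a sequence
$$b_j\to b_\infty\ \text{ in }C^\infty(\mathbb T),\qquad \tau_j\to\infty,\qquad 0\le\kappa_j=o(\tau_j^2),\tag{8}$$
where $b_j$ and $b_\infty$ are symmetric positive definite. We usually omit $j$, and all estimates are meant for large $j$. Put
$$Q:=-\nabla\cdot b\nabla-\kappa\rho(b),\qquad Q_\phi:=e^{\tau\phi}Qe^{-\tau\phi},\qquad L:=L_{b_\infty}.$$

A weight is *admissible* if it has no critical points and has the form $\phi(y)=\ell\cdot y+\phi_0(y)$, with $\ell\in\mathbb Q^n$ and $\phi_0\in C^\infty(\mathbb T)$. Near a noncritical point, any smooth function agrees with an admissible weight. To see this, subtract an affine function of rational slope close to its tangent and cut off the remainder in a small ball.

For admissible $\phi$ the operator $Q_\phi$ acts on $\mathbb T$, its adjoint is $Q_{-\phi}$, and
$$\|U\|_{H^2}+\tau\|U\|_{H^1}\le C\big(\|Q_\phi U\|+\tau^2\|U\|\big).\tag{9}$$
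Fix $K$ with $b_\infty\nabla\phi\cdot\nabla\phi<K\sin^2(\pi/n)$, and define
$$Z:=(K\tau^2)^{-1}Q_\phi,\qquad S:=(1+Z)^{-n},\qquad A=A_\phi:=1-S.$$
We have $\operatorname{Re}Z\ge-\sin^2(\pi/n)$. Hence $1+Z$ has a uniformly bounded inverse, and so does $1-\varpi+Z$ for each $n$th root of unity $\varpi\ne1$. The identities
$$A=\sum_{i=1}^n(1+Z)^{-i}Z=\prod_{\varpi^n=1}(1-\varpi+Z)\,S$$
give
$$\|AU\|\le C\|ZU\|,\qquad \|ZSU\|+\|U-SU\|\le C\|AU\|.\tag{10}$$
By (9), the Schatten $n$-norm of $(1+Z)^{-1}$ is $O(\tau)$. Thus $S$ and $1-A^*A$ have trace norm $O(\tau^n)$.

### 2.1 Small singular values and the determinant

**Lemma 1.** *There is $s_0>0$ such that, for $s\le s_0$, the operator $A$ has at most $C\tau^n(s^2+\tau^{-1})$ singular values in $[0,s]$.*

*Proof.* We may assume $s\ge\tau^{-1/2}$. By (10), $S$ maps the span of the corresponding singular vectors injectively onto a space $Y$ on which $\|ZU\|\le Cs\|U\|$.

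Take a partition $\sum\zeta_i^2=1$ adapted to $O(s^{-n})$ cubes of side comparable to $s$, with bounded overlap. Let $Z_i$ be the operator in $\tau^{-1}D$ with constant symbol
$$K^{-1}\big(b(\xi+i\nabla\phi)\cdot(\xi+i\nabla\phi)-\kappa\tau^{-2}\rho(b)\big),$$
the coefficients being frozen at the centre of the $i$th cube. By (9), freezing produces errors $O(s)$ and commutators produce errors $O((\tau s)^{-1})=O(s)$. Therefore
$$\sum_i\|Z_i\zeta_iU\|^2\le C_1s^2\|U\|^2,\qquad U\in Y.$$

Expand $\zeta_iU$ in a Fourier series on its cube. The frequencies $\xi$ form a lattice with spacing comparable to $(\tau s)^{-1}\le s$. As $\nabla\phi\ne0$, the real and imaginary parts of the symbol vanish transversally on an ellipsoid of codimension two. So the squared modulus of the symbol is at most $2C_1s^2$ at only $O(s^2(\tau s)^n)$ lattice points. If these Fourier coefficients vanish for every $i$, the last inequality forces $U=0$. Hence $\dim Y\le C\tau^ns^2$. ∎

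For $\eta=e^{-\epsilon\tau}$ define
$$F(\phi,\eta):=\frac12\log\det\frac{A^*A+\eta^2}{1+\eta^2}.$$
Let $c_n$ be $(2\pi)^{1-n}$ times the volume of the unit ball of $\mathbb R^{n-1}$.

**Lemma 2.** *There is $J_0$, depending only on $K$ and $b_\infty$, such that*
$$\limsup_j\big|\tau^{-n}F(\phi,e^{-\epsilon\tau})-J(\phi)\big|\le C_\phi\,\epsilon,\qquad J(\phi):=J_0+\frac{c_n}{n}\int_{\mathbb T}(\hat b_\infty\nabla\phi\cdot\nabla\phi)^{n/2}.\tag{11}$$

*Proof.* Fix $s\le s_0$ and let $G_s(t)=\frac12\log\max(t,s^2)$. We first compare $F$ with $\operatorname{tr}G_s(A^*A)$. Singular values above $s$ contribute $O_s(\eta^2\tau^n)$ to the difference. By Lemma 1, the others contribute at most
$$C\tau^ns^2+C\tau^n\int_\eta^s(t^2+\tau^{-1})\frac{dt}t\le C\tau^n(s^2+\epsilon).$$

Put $p=b_\infty(\xi+i\nabla\phi)\cdot(\xi+i\nabla\phi)$ and $\Theta(z)=1-(1+z/K)^{-n}$. By (8) and the elliptic parametrix construction, $(1+Z)^{-1}$ differs from the semiclassical quantisation of $(1+p/K)^{-1}$ by $o(\tau)$ in Schatten $n$-norm. The product and trace formulas [24] then give
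$$\tau^{-n}\operatorname{tr}G(A^*A)\to(2\pi)^{-n}\iint G(|\Theta(p)|^2)\,dy\,d\xi$$
for polynomials $G$ with $G(1)=0$. This extends to $G_s$ by uniform polynomial approximation of $G_s(t)/(1-t)$. As $s\to0$, the right-hand side tends to $(2\pi)^{-n}\iint\log|\Theta(p)|$.

To compute this integral, fix $y$. A linear change of $\xi$, with Jacobian $(\det b_\infty)^{-1/2}$, turns $p$ into $(t+i\beta)^2+|\xi'|^2$, where $\beta^2=b_\infty\nabla\phi\cdot\nabla\phi$. For $\xi'\neq0$, the function $z\mapsto\Theta(z^2+|\xi'|^2)$ is positive on the real axis and equals $1+O(|z|^{-2})$ at infinity. In the strip $0\le\operatorname{Im}z\le\beta$ it has no pole, and its only possible zero is the simple zero $i|\xi'|$. By the argument principle,
$$\int_{\mathbb R}\log\left|\frac{\Theta((t+i\beta)^2+|\xi'|^2)}{\Theta(t^2+|\xi'|^2)}\right|dt=2\pi(\beta-|\xi'|)_+.$$
Integration in $\xi'$ and $y$ gives $J(\phi)$. ∎

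### 2.2 Densities of approximate null functions

Let $\Pi_\phi(s)$ be the spectral projection of $|A_\phi|$ onto $[0,s]$. By Lemma 1, the positive measures
$$f\mapsto\tau^{1-n}\operatorname{tr}\big(f\,\Pi_{\pm\phi}(e^{-\epsilon\tau})\big)$$
have mass bounded independently of $\epsilon$. Pass to a subsequence along which they converge weakly, for all rational $\epsilon>0$, to measures $\mu_{\pm\phi,\epsilon}$. As $\epsilon\downarrow0$, these increase to finite measures $\mu_{\pm\phi}$.

**Proposition 1.** *For every admissible weight,*
$$\mu_{-\phi}-\mu_\phi=c_n\,L\phi\;dy.\tag{12}$$

*Proof.* Let $0\le f\in C^\infty(\mathbb T)$, and let $F(z)$ be the functional $F$ formed with $e^{z\tau f}Ae^{-z\tau f}$. For small real $z$ it equals $F(\phi+zf,\eta)$.

The function $F(z)$ is subharmonic. Indeed, if $e^{z\tau f}Se^{-z\tau f}$ is compressed to a fixed finite dimensional space, the Cauchy–Binet formula expresses the determinant as a sum of squared moduli of holomorphic functions. Such compressions converge in trace norm, locally uniformly in $z$. By unitary invariance $F(z)$ depends only on $\operatorname{Re}z$, so it is convex.

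Bounding $F'(0)$ by difference quotients and using Lemma 2, we obtain
$$\lim_{\epsilon\to0}\limsup_j\Big|\tau^{-n}F'(0)+c_n\int fL\phi\Big|=0.$$

Let $Y=(A^*A+\eta^2)^{-1}A^*$. Since $A-1$ is trace class,
$$F'(0)=\tau\operatorname{Re}\operatorname{tr}(Y[f,A])=\tau\operatorname{Re}\operatorname{tr}(f[A,Y])=\tau\operatorname{tr}f\big(g_\eta(A^*A)-g_\eta(AA^*)\big),$$
where $g_\eta(t)=\eta^2/(t+\eta^2)-\eta^2/(1+\eta^2)$. Moreover,
$$1_{[0,\eta^4]}(t)-C\eta|1-t|\le g_\eta(t)\le1_{[0,\eta]}(t)+C\eta|1-t|.$$
Thus all limit points of $\tau^{1-n}\operatorname{tr}fg_\eta(A^*A)$ lie between $\mu_{\phi,2\epsilon}(f)$ and $\mu_{\phi,\epsilon/2}(f)$. The same holds for $AA^*$ with $-\phi$ in place of $\phi$. Now let $\epsilon\to0$. ∎

**Lemma 3.** *If $O$ is open and $\mu_{\phi,2\epsilon}(O)>0$, there are $c>0$ and real spaces $Y_j\subset H^2(\mathbb T)$, of dimension at least $c\tau^{n-1}$, on which*
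$$\|Q_\phi U\|\le\tfrac12e^{-\epsilon\tau}\|U\|,\qquad\|U\|_O\ge c\|U\|.$$
*In particular, if $L\phi>0$ on $O\neq\emptyset$, such spaces exist for $Q_{-\phi}$ and some $\epsilon>0$.*

*Proof.* Let $\Pi=\Pi_\phi(e^{-2\epsilon\tau})$. The real operator $\Pi1_O\Pi$ has spectrum in $[0,1]$, rank at most $C\tau^{n-1}$ and trace at least $c'\tau^{n-1}$. So at least $c''\tau^{n-1}$ of its eigenvalues exceed some $c''>0$. Apply $S$ to the span of their eigenvectors and use (10). The last assertion follows from (12). ∎

## 3 Carleman estimates beyond pseudoconvexity

We now show that, for random coefficients, $Q_\phi$ and its adjoint cannot both have approximate null functions at the same place. Formula (12) then decides which of the two has them.

### 3.1 Definition of non-resonance

Fix $\chi\in C_0^\infty(B(0,3))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,2)$. A *frame* is a tuple $(x_0,R,\lambda,\tau)$ with $0<R\le1$, $\tau\in\mathbb N$ and $0\le\lambda R^2\le\tau^2$. It defines an operator $Q$ on $\mathbb T$ through
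$$b(y)=\chi(y)a(x_0+Ry)+(1-\chi(y))\mathrm{Id},\qquad\kappa=\lambda R^2.$$
On $B(0,2)$ this is $R^2P$ in the variable $y$.

Given an admissible $\phi$, an *$\epsilon$-pair* consists of real $U,V\in H^2(\mathbb T)$ with
$$\|U\|,\|V\|\le1,\qquad\|Q_\phi U\|,\|Q_{-\phi}V\|<e^{-\epsilon\tau}.$$
For $u=e^{-\tau\phi}U$ and $v=e^{\tau\phi}V$, set
$$T(u,v):=\tfrac12(\nabla u\otimes\nabla v+\nabla v\otimes\nabla u)-\frac{\kappa\rho(b)}{n-2}\,uv\,b^{-1}.$$
Then $\|T\|_{L^1}\le C\tau^2$ by (9), and
$$\frac{\partial}{\partial t_{k,l}}(Q_\phi U,V)=\int\chi(y)\,e_k(x_0+Ry)\operatorname{tr}(E_lT)\,dy.\tag{13}$$

**Definition 1.** A frame is *$(\phi,\epsilon)$-resonant* if (13) has modulus greater than $e^{-\epsilon\tau/(6n+6)}$ for some $\epsilon$-pair, some $l$ and some $|k|\le\tau^{\log\tau}$.

Resonance is an open condition on $(a,\lambda)$, so it defines a measurable event.

**Lemma 4.** *For $\tau\ge\tau_0(\phi,\epsilon)$, each frame is $(\phi,\epsilon)$-resonant with probability at most $e^{-\epsilon\tau/7}$. This is uniform for $a_0$ in a bounded, uniformly elliptic set.*

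*Proof.* Put $\eta=e^{-\epsilon\tau}$, $\delta=\eta^{1/(6n+6)}$, $\Lambda=\tau^6/\delta$ and $m=\lceil\tau\Lambda^n\rceil$. Fix $k,l$ and all variables other than $t=t_{k,l}$. Write $q_t(U,V)=(Q_\phi U,V)$, so that
$$|q_t'(U,V)|\le C\tau^2\|U\|_{H^1}\|V\|_{H^1},\qquad|q_t''(U,V)|\le C\tau^2\|U\|\|V\|.$$
Call $t$ bad if $|q_t'(U,V)|>\delta$ for some $\epsilon$-pair at the parameter $t$.

Suppose that a subinterval of $[-\sigma_k,\sigma_k]$, with length $\eta^{1/3}$ and centre $t_0$, contains bad points $t_1,\dots,t_m$ at mutual distances at least $\eta^{2/3}$. Let $U_i,V_i$ be the corresponding pairs. For all $i,i'$,
$$|q_{t_i}(U_i,V_{i'})-q_{t_{i'}}(U_i,V_{i'})|\le2\eta.$$
Hence the matrix $\mathsf M=(q'_{t_0}(U_i,V_{i'}))$ has off-diagonal entries $O(\tau^2\eta^{1/3})$, while its diagonal entries have modulus at least $3\delta/4$. Since $m\tau^2\eta^{1/3}=o(\delta)$, all its singular values exceed $\delta/2$.

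Split each $U_i$ into its Fourier modes below and above $\Lambda$. The low modes give a matrix of rank at most $C\Lambda^n$. By (9), the high modes have $H^1$-norm at most $C\tau^2/\Lambda$. The matrix they give is a product of two Hilbert–Schmidt maps and has trace norm at most $Cm\tau^5/\Lambda$. Therefore
$$(m-C\Lambda^n)\delta/2\le Cm\delta/\tau,$$
which is false for large $\tau$.

So the bad points fill at most a fraction $2m\eta^{1/3}\le\tau^C\eta^{1/6}$ of each such subinterval. For $|k|\le\tau^{\log\tau}$ we have $\sigma_k\ge\eta^{1/3}$, and hence $t$ is bad with probability at most $2\tau^C\eta^{1/6}$. Sum over the $e^{o(\tau)}$ choices of $k,l$. ∎

Fix a countable set $\Phi$ of admissible weights that is dense among them for uniform convergence.

**Definition 2.** For a fixed realisation $a$, a sequence of frames $(x_j,R_j,\lambda_j,\tau_j)$ is *non-resonant* if:

1. $(x_j,R_j)$ converges, $\tau_j\to\infty$, $\lambda_jR_j^2=o(\tau_j^2)$, and $R_j\ge\tau_j^{-C}$ for some $C$;
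2. for each $\phi\in\Phi$ and each rational $\epsilon>0$, only finitely many of the frames are $(\phi,\epsilon)$-resonant.

Such a sequence satisfies (8). Moreover, for every admissible $\phi$ and every $\epsilon>0$ there is $\beta>0$ such that, for large $j$, all $\epsilon$-pairs obey
$$\Big|\int\chi(y)e^{iRk\cdot y}\,T\,dy\Big|\le e^{-\beta\tau},\qquad|k|\le\tau^{\log\tau}.\tag{14}$$
Indeed, take $\phi'\in\Phi$ with $|\phi-\phi'|\le\delta$, where $\delta$ is much smaller than $\epsilon$. Multiplying $U$ and $V$ by $e^{\tau(\pm(\phi'-\phi)-\delta)}$ gives an $\epsilon$-pair for $\phi'$, and multiplies $T$ by $e^{-2\delta\tau}$.

### 3.2 Separation of approximate null functions

We need two deterministic tools. The first is a standard multiplier estimate.

**Lemma 5.** *There are $r_*,C>0$, depending on bounds for $b$ and $b^{-1}$ but not on $\kappa$, such that $\|z\|_{H^1}\le C\|Qz\|$ for all $z\in H^2_0(B(y_0,r_*))$.*

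*Proof.* Let $g$ be the metric associated with $b$, and let $X=y-y_0$. Integration by parts gives
$$\int Qz\,\big(Xz+\tfrac12z\operatorname{div}_gX\big)\,dy=\int\Big(\nabla^gX(\nabla^gz,\nabla^gz)-\tfrac14z^2\Delta_g\operatorname{div}_gX\Big)dv_g.$$
Since $\nabla^gX=g+O(r_*)$, the claim follows from Poincaré's inequality when $r_*$ is small. ∎

The second is a theorem of Logunov and Malinnikova [16, Theorem 5.1], which we use in $\mathbb R^{n+1}$. There is $d_0<n$ with the following property. Suppose that $\nabla\cdot(\mathsf A\nabla z)=0$ in a bounded domain $D\subset\mathbb R^{n+1}$, with $\mathsf A$ symmetric, elliptic and Lipschitz. Let $D'\Subset D$, and let $\Sigma\subset D'$ have Hausdorff content at least $c_1>0$ in a dimension $d>d_0$. Then
$$\sup_{D'}|\nabla z|\le C\big(\sup_\Sigma|\nabla z|\big)^\gamma\big(\sup_D|\nabla z|\big)^{1-\gamma}.\tag{15}$$
The constants $C,\gamma>0$ depend only on $D,D',d,c_1$ and the ellipticity and Lipschitz constants.

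**Lemma 6.** *Consider a non-resonant sequence, an admissible $\phi$ and $\epsilon>0$. For all sufficiently small $r$, all $y_0\in B(0,1)$ and every sequence of $\epsilon$-pairs,*
$$\min\big(\|U_j\|_{B(y_0,r)},\|V_j\|_{B(y_0,r)}\big)\to0.$$

*Proof.* Suppose that both norms stay above a positive constant along a subsequence. We will find a ball of polynomial size on which $T$ is nearly constant and not too small, contradicting (14).

Normalise $\phi(y_0)=0$, and write $B_s=B(y_0,s)$ and $M=e^{r\tau}$. The letter $N$ denotes constants independent of $r$ and $j$. Inequalities hold for $j$ large depending on $r$, so powers of $\tau$ can be absorbed into $M$.

*Step 1: exact solutions.* By Lemma 5, duality and interior estimates, there are solutions $u_0,v_0$ of $Qz=0$ in $B_{8r}$ such that
$$\|u-u_0\|_{H^1(B_{6r})}\le M^Ne^{-\epsilon\tau},\qquad\|u_0\|_{C^1(B_{6r})}\le M^N,\tag{16}$$
and likewise for $v_0$.

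We also have $\sup_{B_{2r}}|\nabla u_0|\ge M^{-N}$. Otherwise $U$ would differ from a multiple of $e^{\tau\phi}$ by $o(1)$ in $L^2(B_{2r})$. As $\phi$ has no critical points, $\|e^{\tau\phi}\|_{B_r}=o(\|e^{\tau\phi}\|_{B_{2r}})$, and we would get $\|U\|_{B_r}\to0$. The same lower bound holds for $v_0$.

Choose $m\in\mathbb N$ with $d:=nm/(m+1)>d_0$. Following the lifting argument of [5], note that $z(y)\cosh(\sqrt\kappa\,t)$ solves a divergence form equation with matrix $\operatorname{diag}(b,\rho(b))$. Its gradient at $t=0$ is $(\nabla z,0)$. After scaling by $r$, estimate (15) gives
$$\sup_\Sigma|\nabla u_0|>M^{-N},\qquad\sup_\Sigma|\nabla v_0|>M^{-N}\tag{17}$$
for every $\Sigma\subset B_{2r}$ of $d$-dimensional content at least $c_1r^d$. Here $N$ depends on $c_1$.

*Step 2: regular balls.* For $\varrho\le1/\tau$, call a solution $z$ *regular* on $B(y,\varrho)$ if $|\nabla z|\le4|\nabla z(y)|$ there. In that case
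$$\kappa|z|+|D^2z|\le C\varrho^{-1}|\nabla z(y)|\quad\text{on }B(y,\varrho/2).\tag{18}$$
The first term is bounded by testing the equation with a bump function, and the second by Schauder estimates for $z-z(y)$.

If $z$ is not regular on $B(y,\varrho)$, move to a point of this ball where its gradient is more than four times as large. For $u_0$ or $v_0$, starting from a gradient of size at least $M^{-N}$, this process stops after $O(Nr\tau)$ steps by (16). For small $r$ that is fewer than $\tau$ steps.

By (17), $|\nabla u_0|\ge M^{-N}$ on at least half of $B_r$. Choose at least $c\tau^{nm}$ points in this set, at mutual distances at least $r\tau^{-m}$, and run the process with $\varrho=r\tau^{-m-1}/8$. We obtain points $y_i$ at mutual distances at least $r\tau^{-m}/2$. By (18), for a small fixed $c_2$,
$$\tfrac12M^{-N}\le\tfrac12|\nabla u_0(y_i)|\le|\nabla u_0|\le2|\nabla u_0(y_i)|\quad\text{on }B(y_i,2c_2\varrho).$$

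Let $\Sigma=\bigcup_i B(y_i,c_2\varrho)$, equipped with normalised volume. A ball of radius $sr$ has mass at most $C\min(1,s^n)$ if $s\ge\tau^{-m}$. Otherwise its mass is at most $C\tau^{-nm}\min(1,(s\tau^{m+1})^n)$. Both bounds are at most $Cs^d$, so $\Sigma$ has content at least $cr^d$.

By (17) there is a point of $\Sigma$ where $|\nabla v_0|\ge M^{-N}$. From it, run the process for $v_0$ with radius $\varrho'=c_2\varrho/(2\tau)$. This yields a ball $B(y',\varrho')$ on which both $u_0$ and $v_0$ are regular, with both gradients at $y'$ at least $M^{-N}$.

*Step 3: testing.* Let $T_0=T(u_0,v_0)$. Since $n\ge3$, we can evaluate $T_0$ on a vector orthogonal to both gradients. This gives $\kappa|u_0v_0|\le C|T_0|$, and then also $|\nabla u_0||\nabla v_0|\le C|T_0|$. Together with (18), these bounds show that
$$|T_0(y')|\ge M^{-N},\qquad|T_0-T_0(y')|\le\tfrac12|T_0(y')|\quad\text{on }B':=B(y',c\varrho').$$
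The radius of $B'$ is comparable to $r\tau^{-m-2}$.

Consider the periodised Gaussian of width $\tau^{-m-3}$,
$$\Gamma(y)=\Big(\frac R{2\pi}\Big)^n\sum_k e^{-R^2\tau^{-2m-6}|k|^2}e^{iRk\cdot(y-y')}.$$
It is positive and bounded by a power of $\tau$. Its integral over $B'$ tends to one, and it is $O(e^{-c_r\tau^2})$ on $\operatorname{supp}\chi\setminus B'$. Since $R\ge\tau^{-C}$, the terms with $|k|>\tau^{\log\tau}$ sum to $O(e^{-\tau^2})$. Using (16) for the lower bound and (14) for the upper bound, we find
$$\tfrac13M^{-N}-M^Ne^{-\epsilon\tau}\le\Big|\int\Gamma\chi T\Big|\le e^{-\beta\tau/2}.$$
This is impossible when $Nr<\min(\epsilon,\beta)/2$. ∎

**Proposition 2.** *Consider a non-resonant sequence and an admissible $\phi$. Suppose that $L\phi>0$ on the closure of a ball $D'\Subset B(0,1)$. Then for every $\epsilon>0$ and all large $j$,*
$$\|U\|\le e^{\epsilon\tau}\|Q_\phi U\|,\qquad U\in H_0^2(D').$$

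*Proof.* If not, there are unit vectors $U_j\in H^2_0(D')$ with $\|Q_\phi U_j\|<e^{-\epsilon\tau}$ along a subsequence. We may assume that $U_j^2\,dy$ converges weakly. Let $y_0\in\overline{D'}$ belong to the support of the limit. We will construct a partner for $U_j$ that violates Lemma 6 at $y_0$.

Choose a slightly larger ball $D\Subset B(0,1)$ and $\zeta\in C_0^\infty(D)$, with $0\le\zeta\le1$ and $\zeta=1$ near $\overline{D'}$. Choose $0\le\vartheta\in C^\infty(\mathbb T)$ that vanishes near $\overline{D'}$ and is positive on $\operatorname{supp}\nabla\zeta$. Take $\vartheta$ so small that $\psi=\phi-\vartheta$ is admissible and $L\psi>0$ on $\overline D$.

Decrease $\epsilon$ so that $\vartheta>2\epsilon$ on $\operatorname{supp}\nabla\zeta$. Then fix a ball $O=B(y_0,r)$ to which Lemma 6 applies for $(\phi,\epsilon)$, and on which $\zeta=1$ and $\vartheta=0$.

Pass to a subsequence that defines $\mu_{\pm\psi}$. By Lemmas 3 and 6, the supports of $\mu_{\psi,s}$ and $\mu_{-\psi,s}$ do not meet in $B(0,1)$, for any rational $s>0$. These supports increase as $s\downarrow0$, so $\mu_\psi$ and $\mu_{-\psi}$ are mutually singular in $B(0,1)$. By (12), $\mu_\psi=c_n(L\psi)_-\,dy$ there. In particular $\mu_\psi$ vanishes near $\overline D$.

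Lemma 3 provides $\epsilon'>0$ and spaces $Y$ of dimension at least $c\tau^{n-1}$ on which
$$\|Q_{-\psi}V\|\le e^{-2\epsilon'\tau}\|V\|,\qquad\|V\|_O\ge c\|V\|.$$
Let $X$ be the span of the eigenfunctions of the form $\|Q_\psi\cdot\|^2$ on $H_0^2(D)$ with eigenvalues at most $e^{-2\epsilon'\tau}$. By (10), $\|(1-\Pi_\psi(e^{-\epsilon'\tau}))U\|\le C\tau^{-2}\|U\|$ on $X$. Hence
$$\dim X\le2\operatorname{tr}\big(1_D\Pi_\psi(e^{-\epsilon'\tau})\big)=o(\tau^{n-1}).$$

We can therefore choose a unit vector $V\in Y$ with $Q_{-\psi}V\perp X$. It satisfies
$$|(Q_{-\psi}V,U)|\le e^{-\epsilon'\tau}\|Q_\psi U\|,\qquad U\in H_0^2(D).$$
By the Hahn–Banach theorem, there is $V_1\in L^2(D)$ with $\|V_1\|_D\le e^{-\epsilon'\tau}$ and $Q_{-\psi}(V-V_1)=0$ in $D$.

Put $V_2=\frac12\zeta e^{-\tau\vartheta}(V-V_1)$. Then $\|V_2\|\le1$ and $\|V_2\|_O\ge c/3$. Only the commutator with $\zeta$ contributes to $Q_{-\phi}V_2$, so Caccioppoli's inequality gives $\|Q_{-\phi}V_2\|\le C\tau e^{-2\epsilon\tau}$. Thus $U_j,V_2$ is an $\epsilon$-pair that contradicts Lemma 6. ∎

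### 3.3 Subharmonicity of growth profiles

We use the nonlinear potential theory of [9]. An upper semicontinuous function is *$n$-subharmonic* if it obeys the comparison principle with continuous weak solutions of $Lz=0$ on relatively compact open subsets. In the locally bounded case, this means that it is a weak subsolution in $W^{1,n}_{\rm loc}$ that equals its essential upper limit at every point [9, Chapter 7]. Solutions of $Lz=\text{const}$ are $C^1$ [20], and hence smooth away from their critical points.

The next lemma adapts the comparison argument of Juutinen, Lindqvist and Manfredi [12] to variable coefficients.

**Lemma 7.** *Let $\Psi$ be locally bounded and upper semicontinuous, but not $n$-subharmonic. Then there is a smooth $f$ such that $\Psi+f$ has a strict local maximum at a point where $\nabla f\ne0$ and $Lf>0$.*

*Proof.* There are a relatively compact open set $D$ and a solution $z_0\in W^{1,n}(D)$ such that $\Psi-z_0$ is negative near $\partial D$ and positive somewhere. Let $z$ solve $Lz=-\nu$ with the same boundary values. Then $z\ge z_0$, and $z\to z_0$ locally uniformly as $\nu\downarrow0$. Fix $\nu>0$ such that $\Psi-z$ is still positive somewhere.

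Maximise $\Psi(x)-z(y)-k|x-y|^4$ with $x,y$ in a large compact subset of $D$. For large $k$ the maximum is attained at interior points $x,y$, and $|x-y|\to0$ as $k\to\infty$.

Suppose that $x=y$. Then $z(y)+k\delta^4-2k|\cdot-y|^4$ lies below $z$ on $\partial B(y,\delta)$. For small $\delta$ its $n$-Laplacian exceeds $-\nu$ in this ball. By comparison it lies below $z$ at $y$, which is false.

So $x\ne y$, and $p:=\nabla z(y)=4k|x-y|^2(x-y)$ is nonzero and bounded uniformly in $k$. Write $Lf=\operatorname{tr}(G(x,\nabla f)D^2f)+H(x,\nabla f)$. Here $G$ is positive definite and homogeneous of degree $n-2$ in the gradient, and $H$ is homogeneous of degree $n-1$. Define
$$Y(x')=y+G(y,p)^{1/2}G(x,p)^{-1/2}(x'-x),$$
$$f(x')=-z(Y(x'))-k|x'-Y(x')|^4-|x'-x|^4.$$
Then $\Psi+f$ has a strict local maximum at $x$, and $\nabla f(x)=-p$. We have $DY\,G(x,p)\,DY^T=G(y,p)$ and $DY=\mathrm{Id}+O(|x-y|)$. Consequently
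$$Lf(x)=\nu+O(|p|^{n-1}|x-y|),$$
which is positive for large $k$. ∎

The *profile* of a sequence $u_j$ is the upper semicontinuous function
$$\psi(y):=\lim_{r\to0}\limsup_j\tau_j^{-1}\log\|u_j\|_{B(y,r)}.$$
For continuous $f$, a finite covering shows that $\limsup\tau^{-1}\log\|e^{\tau f}u_j\|_E$ is at most $\max_E(\psi+f)$ when $E$ is compact. It is at least $\sup_E(\psi+f)$ when $E$ is open.

The following statement replaces the subharmonicity of $\log|f|$.

**Proposition 3.** *Consider a non-resonant sequence and an open set $D\subset B(0,1)$. Let $u_j\in H^2_{\rm loc}(D)$ satisfy $\|u_j\|_D\le e^{C\tau}$ and $\|Qu_j\|_D\le e^{c\tau}$, with $c,C\in\mathbb R$. Then $\Psi=\max(\psi,c)$ is $n$-subharmonic in $D$ for $L_{b_\infty}$.*

*Proof.* Otherwise take $f$ and a maximum point $y_0$ from Lemma 7. If $\Psi(y_0)=c$, then $f$ itself has a local maximum at $y_0$, contradicting $\nabla f(y_0)\ne0$. Hence $\psi(y_0)>c$.

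Let $\zeta$ be a cutoff that equals one near $y_0$ and has small support. Extend $f$ to an admissible weight, and apply Proposition 2 to $e^{\tau f}\zeta u_j$. Estimating the commutator by Caccioppoli's inequality, we get
$$(\psi+f)(y_0)\le\max\Big\{\max_{\operatorname{supp}\zeta}(c+f),\ \max_{\operatorname{supp}\nabla\zeta}(\Psi+f)\Big\}.$$
If the support is small enough, both terms on the right are smaller than the left-hand side. ∎

### 3.4 The optimal class of weights

**Theorem 1.** *Fix $\lambda\ge0$. For almost every $a$ in (4), the following statements hold for all open $D\subset\mathbb R^n$ and all $\phi\in C(D)$.*

*(i) The weight $\phi$ is $n$-subharmonic for $L_a$ if and only if the following is true: for each compact $E\subset D$ and each $\epsilon>0$, there is $\tau_0$ such that (6) holds for all $u\in H^2$ supported in $E$.*

*(ii) Let $\phi$ be $n$-subharmonic, and let $O\subset D'\Subset D$ be nonempty and open. Suppose that on $O$ the weight is smooth, with $\nabla\phi\ne0$ and $L_a\phi>0$. Then, along a sequence $\tau\to\infty$, there are solutions of $Pv=0$ in $D'$ with*
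$$\|e^{-\tau\phi}v\|_{D'}=1,\qquad\|e^{-\tau\phi}v\|_O\ge\tfrac12.$$

*Proof.* By Lemma 4 and the Borel–Cantelli lemma, almost surely the sequence $(x_0,1,\lambda,\tau)_\tau$ is non-resonant for every $x_0\in\mathbb Q^n$. Fix such an $a$.

*The estimate.* Let $\phi$ be $n$-subharmonic. It suffices to consider integer $\tau$. If (6) fails, there are $u_j$ supported in $E$ with
$$\|e^{\tau_j\phi}u_j\|=1,\qquad\|e^{\tau_j\phi}Pu_j\|\le e^{-\epsilon\tau_j}.$$
Their profile satisfies $\max(\psi+\phi)=0$ and equals $-\infty$ outside $E$. Put $z=(\psi+\phi+\epsilon/2)_+$.

On a small ball where $\phi$ oscillates by less than $\epsilon/4$, apply Proposition 3 with $c=\sup(-\phi)-\epsilon$. On this ball $z=(\Psi+\phi+\epsilon/2)_+$, where $\Psi$ is bounded and $n$-subharmonic. Thus $z\in W^{1,n}$, it has compact support, and locally $\nabla\Psi=\nabla z-\nabla\phi$ on $\{z>0\}$.

Test the local inequalities for $\Psi$ with $z$ times a partition of unity, and sum. Then add the inequality for $\phi$, tested with $z$. Since $\mathcal A$ is odd, this gives
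$$\int\big(\mathcal A(x,\nabla z-\nabla\phi)-\mathcal A(x,-\nabla\phi)\big)\cdot\nabla z\le0.$$
By strict monotonicity, $z=0$ almost everywhere. Each $\Psi$ equals its essential upper limit, so $z=0$ everywhere. This contradicts $\max z=\epsilon/2$.

*Part (ii).* After shrinking $O$ and translating, we may regard $\phi|_O$ as the restriction of an admissible weight. Take a ball $O_1\Subset O$ and $\zeta\in C_0^\infty(O)$ equal to one near $\overline{O_1}$. Take a small smooth periodic $\vartheta\ge0$ that vanishes on $O_1$ and is positive on $\operatorname{supp}\nabla\zeta$.

Let $V$ be a unit vector given by Lemma 3 for $Q_{-(\phi-\vartheta)}$ and $O_1$. Then $v_0=\zeta e^{\tau(\phi-\vartheta)}V$ is supported in $O$, and for some $\epsilon>0$,
$$\|e^{-\tau\phi}v_0\|\ge c,\qquad\|e^{-\tau\phi}Pv_0\|\le e^{-2\epsilon\tau}.$$
By (6) and duality, there is $v_1$ with $Pv_1=Pv_0$ in $D'$ and $\|e^{-\tau\phi}v_1\|_{D'}\le e^{-\epsilon\tau}$. Normalise $v_0-v_1$.

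*The converse in (i).* If $\phi$ is not $n$-subharmonic, take $f$ and $y_0$ from Lemma 7, with $(\phi+f)(y_0)=0$. Choose a small ball $D'$ about $y_0$ and a cutoff $\zeta\in C_0^\infty(D')$ equal to one near $y_0$. For some $\epsilon>0$ we have $\phi+f<-3\epsilon$ on $\operatorname{supp}\nabla\zeta$.

Apply (ii) to $f$ and a ball $O$ on which $\zeta=1$ and $\phi+f>-\epsilon$. We obtain
$$\|e^{\tau\phi}\zeta v\|\ge\tfrac12e^{-\epsilon\tau},\qquad\|e^{\tau\phi}P(\zeta v)\|\le C\tau e^{-3\epsilon\tau},$$
so (6) fails. ∎

## 4 Optimal stability and optimal error estimates

We now use the two parts of Theorem 1 to bound the exponent from below and from above.

**Theorem 2.** *Fix $\lambda\ge0$. For almost every $a$ in (4), and all $\omega,B,\Omega$ as in Section 1.1, let $\alpha=\min_{\overline B}w$. Then (2) holds for $0<\theta<\alpha$ and fails for $\alpha<\theta\le1$. In the latter case it fails even if $\|u\|_\Omega$ is replaced by any norm $\|u\|_{H^{k+1}(\Omega)}$.*

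*Proof.* Let $a$ be as in Theorem 1, and let $\delta>0$ be small. Move the two boundaries slightly along a smooth transversal vector field. This gives uniformly Lipschitz sets $\omega'\Subset\omega$ and $\Omega'\Supset\Omega$. By the boundary Hölder estimate [9, Chapter 6] and comparison, their $n$-harmonic measure $w'$ satisfies $|w'-w|\le\delta$ on $\overline\Omega$ if the displacement is small enough.

*Stability.* Choose $\zeta\in C_0^\infty(\Omega\setminus\overline{\omega'})$ equal to one near $\{w\ge\delta\}\setminus\omega$. The support of $\nabla\zeta$ is a compact subset of $\omega\cup\{w<\delta\}$. Apply (6) to $\zeta u$ with the weight $w'$. By Caccioppoli's inequality,
$$e^{(\alpha-\delta)\tau}\|u\|_{B\setminus\omega}\le Ce^{\delta\tau}\big(e^{\tau}\|u\|_\omega+e^{2\delta\tau}\|u\|_\Omega\big),\qquad\tau\ge\tau_0.$$
For $u\neq0$, the choice $\tau=\tau_0+\log(\|u\|_\Omega/\|u\|_\omega)$ gives (2) with $\theta=\alpha-4\delta$.

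*Optimality.* We may assume $\alpha+3\delta<1$. Let $\phi_\nu$ solve $L_a\phi_\nu=\nu>0$ in $\Omega'\setminus\overline{\omega'}$, with the boundary values of $1-w'$. Then $\phi_\nu\le1-w'$, and $\phi_\nu\to1-w'$ locally uniformly as $\nu\to0$. Put $\phi=\max(\phi_\nu,0)$, extended by zero to $\overline{\omega'}$. This function is continuous, and it is $n$-subharmonic in $\Omega'$ by the pasting lemma [9, Chapter 7].

For small $\nu$ there is a ball $O\subset B$ on which $\phi>1-\alpha-3\delta$. Since $L_a\phi=\nu$ there, $\phi$ is not constant. After shrinking $O$, it is smooth and has no critical points in $O$.

Apply Theorem 1(ii) with $\Omega\Subset D'\Subset\Omega'$. We have $\phi\le1$ everywhere and $\phi\le\delta$ on $\omega$. With interior regularity, this gives
$$\|v\|_\omega\le e^{\delta\tau},\qquad\|v\|_{H^{k+1}(\Omega)}\le Ce^{\tau},\qquad\|v\|_B\ge\tfrac12e^{(1-\alpha-3\delta)\tau}.$$
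An estimate with exponent $\theta$ therefore forces $\theta\le\alpha+4\delta$. ∎

The passage from stability to approximation follows the arguments of [4] and [6].

**Corollary 1.** *In the setting of Theorem 2, let $k\ge1$ and $\alpha_1,\alpha_2\in(0,1)$.*

*(i) Suppose that a family of maps $u|_\omega+\delta q\mapsto u_h$, $0<h\le1$, satisfies (5) for all solutions and perturbations. Then $\alpha_1/(1+\alpha_1-\alpha_2)\le\alpha$.*

*(ii) Let $X_h\subset H^1(\Omega)$ be finite element spaces with $\inf_{v\in X_h}\|u-v\|_{H^1}\lesssim h^k\|u\|_{H^{k+1}}$. Let $u_h$ minimise*
$$\|Pv\|_{H^{-1}(\Omega)}^2+\|v-(u+\delta q)\|_\omega^2+h^{2k}\|v\|_\Omega^2$$
*over $v\in X_h$. Then (5) holds with $\alpha_1=\alpha_2=\theta$ for every $0<\theta<\alpha$.*

*Proof.* (i) Regard $u|_\omega$ once as exact data for $u$, and once as a perturbation of the zero solution. The triangle inequality gives
$$\|u\|_B\lesssim h^{\alpha_1k}\|u\|_{H^{k+1}(\Omega)}+h^{(\alpha_2-1)k}\|u\|_\omega.$$
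Balancing the two terms gives a stability estimate with exponent $\alpha_1/(1+\alpha_1-\alpha_2)$, and Theorem 2 applies.

(ii) Put $e=u-u_h$ and $\mathcal E=h^k\|u\|_{H^{k+1}}+\|\delta q\|_\omega$. Comparing $u_h$ with the best approximation of $u$, we get
$$\|Pe\|_{H^{-1}}+\|e\|_\omega+h^k\|e\|_\Omega\lesssim\mathcal E.$$
Unique continuation and compactness give $\|z\|_{H^1}\lesssim\|Pz\|$ on $H_0^2(\Omega)$. By duality there is $e_0$ with $Pe_0=Pe$ and $\|e_0\|_\Omega\lesssim\mathcal E$. Applying (2) to $e-e_0$ yields $\|e\|_B\lesssim h^{(\theta-1)k}\mathcal E$. ∎

**Remark 1.** For $a=\mathrm{Id}$ and concentric balls, $w$ is an affine function of $\log|x|$ in the annulus. The formula for $\alpha$ then gives the exponent of [4].

**Remark 2.** The exceptional set cannot be removed, and a small random perturbation can improve the exponent. Let $n=3$, $\lambda=0$, $r=|(x_1,x_2)|$, and
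$$\omega=\{r<1,\ |x_3|<\ell\},\quad B=\{r<4,\ |x_3|<1\},\quad\Omega=\{r<16,\ |x_3|<\ell+1\}.$$
For $a=\mathrm{Id}$, the functions $\operatorname{Re}(x_1+ix_2)^m$ show that (2) requires $\theta\le1/2$. As $\ell\to\infty$, however, $w$ increases to $\min\{1,(4-\sqrt r)/3\}$, which equals $2/3$ at $r=4$. Also, $w$ depends continuously on $a$. So for $a_0=\mathrm{Id}$, large $\ell$ and every sufficiently small $\sigma_0>0$, estimate (2) holds almost surely with $\theta=3/5$.

## 5 Nodal sets of eigenfunctions

In this section we apply Proposition 3 at all polynomially small scales. Let $(\mathcal M,g_0)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$. We describe a metric by the tensor density $a=\sqrt{\det g}\,g^{-1}$.

Choose finitely many cutoffs $0\le\zeta_\iota\le1$, supported in coordinate balls small enough for Lemma 5, such that the interiors of the sets $\{\zeta_\iota=1\}$ cover $\mathcal M$. Put
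$$a=a_0+\sum_\iota\big(\zeta_\iota W_\iota+s_\iota(1-\zeta_\iota)a_0\big).\tag{19}$$
Here $W_\iota$ is a copy of $W$ in the corresponding chart, $s_\iota$ is uniform on $[-\sigma_0,\sigma_0]$, and all variables are independent. We assume that $\sigma_0>0$ is sufficiently small.

Let $\lambda_i$ be the ordered eigenvalues of $-\Delta_g$. They depend on $a$, so Lemma 4 does not apply to them directly. The next lemma lets us average over them, in the spirit of Wegner's estimate [22].

**Lemma 8.** *For $i$ larger than a deterministic constant, the law of $\lambda_i$, conditioned on all variables other than $s_\iota$, has density at most $1/(2\sigma_0)$.*

*Proof.* As a function of $s_\iota$, the eigenvalue $\lambda=\lambda_i$ is continuous and piecewise analytic. Since $a_0=a+O(\sigma_0)$, its derivative is
$$\begin{aligned}\dot\lambda&=\int(1-\zeta_\iota)\Big(|du|_g^2-\frac{n\lambda}{n-2}u^2\Big)dv_g+O(\sigma_0\lambda)\\&=-\frac2{n-2}\int(1-\zeta_\iota)|du|_g^2\,dv_g+O(1+\sigma_0\lambda),\end{aligned}$$
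for a suitable normalised eigenfunction $u$. The second line follows by testing the equation with $(1-\zeta_\iota)u$.

Apply Lemma 5 to $u$ times a cutoff that equals one near $\operatorname{supp}\zeta_\iota$. This gives
$$\lambda=\int|du|_g^2\,dv_g\le C\int(1-\zeta_\iota)|du|_g^2\,dv_g+C.$$
Hence $\dot\lambda\le-1$ when $\sigma_0$ is small and $\lambda$ is large. ∎

We follow the doubling index through a subdivision into cubes, as in [14]. Cover $\mathcal M$ by finitely many small coordinate cubes $I_0$. Choose them so that a neighbourhood of $I_0$ of width $12\operatorname{diam}I_0$ lies in some $\{\zeta_\iota=1\}$.

Fix integers $m\ge2$ and $\Lambda\ge10$. Divide each $I_0$ into $\Lambda^n$ equal children, and repeat. For an eigenfunction $u$ with eigenvalue $\lambda$, and a cube $I$ with centre $x$ and diameter $r$, set
$$N(I):=\log\frac{\|u\|_{B(x,4r)}}{\|u\|_{B(x,r)}},\qquad\tau(I):=\big\lceil N(I)+r\lambda^{1/2+1/m}\big\rceil.$$

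**Lemma 9.** *There is $C_0\ge2$, independent of $m$ and $\Lambda$, such that the following holds almost surely. For all sufficiently large eigenvalues, all corresponding eigenfunctions, and all cubes with $r\ge\lambda^{-m}$ and $\tau(I)\ge\lambda^{1/m}$,*
$$\sum_{I'\text{ child of }I}\tau(I')^2\le C_0\Lambda^{n-2}\tau(I)^2.\tag{20}$$

*Proof.* For a given $\tau$, consider the frames $(x,4r,\lambda_i,\tau)$ with $i$ as in Lemma 8, $\lambda_i\le\tau^m$ and $r\ge\tau^{-m^2}$. Since $\lambda_i\ge ci^{2/n}$, only polynomially many indices and cubes occur.

For fixed $\lambda$, resonance of $(x,4r,\lambda,\tau)$ does not depend on $s_\iota$. Lemma 4 bounds its probability after conditioning on everything but $W_\iota$. By Lemma 8 and Fubini's theorem, each of our frames is $(\phi,\epsilon)$-resonant with probability at most $C\tau^me^{-\epsilon\tau/7}$. So almost surely, for each $\phi\in\Phi$ and rational $\epsilon>0$, none is resonant once $\tau$ is large.

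Suppose that (20) fails along a sequence with $\lambda\to\infty$. After passing to a subsequence, the frames $(x,4r,\lambda,\tau(I))$ are non-resonant. Indeed $\tau\ge\lambda^{1/m}$, $r\ge\tau^{-m^2}$ and $\kappa\le16\lambda^{-2/m}\tau^2$.

Normalise the rescaled eigenfunctions by $\|u_j\|_{B(0,1/4)}=1$, so that $\|u_j\|_{B(0,1)}\le e^\tau$. We may assume that $\tau^{-1}\log\|u_j\|_D$ converges in $[-\infty,1]$ for every rational ball $D\subset B(0,1)$. The profile satisfies $\psi\le1$, and $\psi\ge0$ somewhere in $\overline{B(0,1/4)}$.

By Proposition 3, for each $c<0$ the function $z=2-\max(\psi,c)\ge1$ is a supersolution, and $\inf_{B(0,1/2)}z\le2$. The weak Harnack inequality bounds $z$ in $L^s(B(0,1/2))$ for every finite $s$. The logarithmic Caccioppoli inequality bounds $\nabla\log z$ in $L^n(B(0,1/2))$. Both are in [9, Chapter 3], and both bounds are independent of $c$. Since $n>2$, Hölder's inequality and the limit $c\to-\infty$ give
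$$\|\psi\|_{H^1(B(0,1/2))}\le C.$$

Let $y'$ be the rescaled centre of a child $I'$, and put $s=1/(4\Lambda)$ and $c'=\sup_{B(y',s)}\psi$. The subsolution $(\psi-c')_+$ vanishes on $B(y',s)$. The local supremum estimate [9, Chapter 3] and Poincaré's inequality yield
$$\limsup_j\frac{N(I')}{\tau(I)}\le\sup_{B(y',5s)}\psi-c'\le Cs^{1-n/2}\|\nabla\psi\|_{B(y',10s)}.$$
These balls lie in $B(0,1/2)$ and have bounded overlap. Also $\tau(I')\le N(I')+\tau(I)/\Lambda+1$. Squaring and summing gives
$$\limsup_j\ \tau(I)^{-2}\sum_{I'}\tau(I')^2\le C\Lambda^{n-2},$$
where $C$ depends only on $n$ and the ellipticity. This is a contradiction if $C_0>C$. ∎

**Theorem 3.** *For almost every metric in (19), estimate (7) holds for all real eigenfunctions with $\lambda>0$. In particular, the metrics satisfying (7) are dense in the $C^\infty$ topology.*

*Proof.* We use two results that hold for every smooth metric. By [7], $N(I)\le C\lambda^{1/2}$ for all cubes. By [14], applied to the harmonic function $u(x)e^{\sqrt\lambda t}$ and combined with the three-ball inequality, there is $p$ such that
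$$\mathcal H^{n-1}(\{u=0\}\cap I)\le Cr^{n-1}(1+N(I))^p\qquad\text{if }r\le\lambda^{-1/2}.\tag{21}$$

Fix a realisation for which Lemma 9 holds for all $m$ and $\Lambda$. Take $m\ge p+2$, and choose $\Lambda$ so large that $m\log C_0/\log\Lambda\le1/m$. Starting from $I_0$, subdivide a cube as long as $r\ge\lambda^{-m}$ and $\tau(I)\ge\lambda^{1/m}$.

There are at most $1+m\log\lambda/\log\Lambda$ successive subdivisions. Iterating (20), we find that the cubes produced in any one generation satisfy
$$\sum_I\tau(I)^2r^{n-2}\le C\lambda^{1/m}\tau(I_0)^2\le C\lambda^{1+3/m}.$$
Since $\tau(I)\ge1$, there are at most $C\lambda^{1+3/m}r^{2-n}$ terminal cubes of diameter $r$.

A terminal cube is of one of two kinds. If $\tau(I)<\lambda^{1/m}$, then $r<\lambda^{-1/2}$ and $N(I)\le\lambda^{1/m}$. Otherwise $r<\lambda^{-m}$, and we use $N(I)\le C\lambda^{1/2}$. Apply (21) and sum the geometric series in $r$ to obtain
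$$\mathcal H^{n-1}(\{u=0\}\cap I_0)\le C\lambda^{1+3/m}\big(\lambda^{p/m-1/2}+\lambda^{p/2-m}\big)\le C\lambda^{1/2+(p+3)/m}.$$
The finitely many remaining eigenvalues are covered by (21). Since $m$ is arbitrarily large, (7) follows. Density follows by letting $\sigma_0\to0$. ∎

**Remark 3.** Together with the lower bound of [15], Theorem 3 shows that the nodal measure is almost surely $\lambda^{1/2+o(1)}$. The example in [19] shows that this does not extend to every smooth metric.

## 6 Conclusion

For almost every smooth metric, the growth profiles of solutions are subharmonic for the $n$-Laplacian. This gives a two-constants theorem in every dimension $n\ge3$. The best stability exponent, and with it the optimal rate in the sense of [4], can therefore be computed from one convex variational problem. The same principle gives the exponent $1/2$ in Yau's conjecture.

The constants in our estimates depend on the realisation and are not explicit. We have not decided the endpoint $\theta=\alpha$ in (2), or whether $\epsilon$ can be removed from (7). The results also do not determine the exponent for a prescribed coefficient, which may be exceptional, as the Euclidean Laplacian is in Remark 2.

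## References

1. Alessandrini, G., Rondi, L., Rosset, E., Vessella, S.: The stability for the Cauchy problem for elliptic equations. Inverse Problems 25 (2009)
2. Berman, R., Boucksom, S.: Growth of balls of holomorphic sections and energy at equilibrium. Invent. Math. 181 (2010)
3. Burman, E., Hansbo, P., Larson, M.G.: Solving ill-posed control problems by stabilized finite element methods: an alternative to Tikhonov regularization. Inverse Problems 34 (2018)
4. Burman, E., Nechita, M., Oksanen, L.: Optimal approximation of unique continuation. Found. Comput. Math. 25 (2025)
5. Burq, N., Moyano, I.: Propagation of smallness and control for heat equations. J. Eur. Math. Soc. 25 (2023)
6. Dahmen, W., Monsuur, H., Stevenson, R.: Least squares solvers for ill-posed PDEs that are conditionally stable. ESAIM Math. Model. Numer. Anal. 57 (2023)
7. Donnelly, H., Fefferman, C.: Nodal sets of eigenfunctions on Riemannian manifolds. Invent. Math. 93 (1988)
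8. Hager, M., Sjöstrand, J.: Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators. Math. Ann. 342 (2008)
9. Heinonen, J., Kilpeläinen, T., Martio, O.: Nonlinear Potential Theory of Degenerate Elliptic Equations. Oxford University Press (1993)
10. Hitrik, M., Sjöstrand, J., Vogel, M.: Weyl laws for exponentially small singular values of the $\bar\partial$ operator. arXiv:2505.07292
11. Hörmander, L.: Linear Partial Differential Operators. Springer (1963)
12. Juutinen, P., Lindqvist, P., Manfredi, J.J.: On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation. SIAM J. Math. Anal. 33 (2001)
13. Korevaar, J., Meyers, J.L.H.: Logarithmic convexity for supremum norms of harmonic functions. Bull. London Math. Soc. 26 (1994)
14. Logunov, A.: Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure. Ann. of Math. 187 (2018)
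15. Logunov, A.: Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture. Ann. of Math. 187 (2018)
16. Logunov, A., Malinnikova, E.: Quantitative propagation of smallness for solutions of elliptic equations. Proc. ICM 2018; arXiv:1711.10076
17. Monsuur, H., Stevenson, R.: Ultra-weak least squares discretizations for unique continuation and Cauchy problems. arXiv:2407.04571
18. OpenAI: Smooth counterexamples to Yau's nodal upper bound in dimensions three and four. Preprint, github.com/openai/math (2026)
19. OpenAI: Power-law violations of Yau's nodal upper bound. Preprint, github.com/openai/math (2026)
20. Tolksdorf, P.: Regularity for a more general class of quasilinear elliptic equations. J. Differential Equations 51 (1984)
21. Uhlenbeck, K.: Generic properties of eigenfunctions. Amer. J. Math. 98 (1976)
22. Wegner, F.: Bounds on the density of states in disordered systems. Z. Phys. B 44 (1981)
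23. Zahariuta, V.: Spaces of harmonic functions. In: Functional Analysis (Essen, 1991). Dekker (1994)
24. Zworski, M.: Semiclassical Analysis. American Mathematical Society (2012)
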